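# The Lee filtration cannot detect exotic 4-spheres without 1-handles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Rasmussen's genus bound, and the concordance invariance of Pardon's link filtration, hold in every homotopy 4-sphere that has a handle decomposition without 1-handles or without 3-handles. Consequently every R-link has the Lee filtration of the unlink, and every knot sharing its zero surgery with a ribbon knot has $s=0$. More generally, we construct filtered cobordism maps for surfaces in the boundary of any 5-dimensional 2-handlebody with vanishing second homology. The proof uses new relations among Hochschild cohomology operators on Khovanov's arc algebras.

## 1. Introduction

Manifolds are smooth and oriented, and $\mathbb F$ is any field. The Lee homology $\mathrm{Lee}(L)$ of a link is a graded, filtered $\mathbb F$-vector space with a basis $\mathfrak s_o$ indexed by the orientations of $L$ [Lee, Ra]. In characteristic 2 we use Bar-Natan's version. Pardon [P] showed that the dimensions $d_L$ of the associated graded pieces are link concordance invariants. For a knot $K$, the two filtration levels are $s_{\mathbb F}(K)\pm1$, where $s_{\mathbb F}$ is Rasmussen's invariant.

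Freedman, Gompf, Morrison and Walker [FGMW] proposed to detect an exotic 4-sphere by finding a knot with $s\ne0$ that is slice in a homotopy ball. Pardon suggested computing the whole filtration on the links that arise in Kirby diagrams of homotopy spheres. He also recorded the opposite possibility: the filtration might be invariant under concordance in every homotopy $S^3\times I$.

**Previous results.** Kronheimer and Mrowka [KM] announced that the genus bound for $s$ holds in all homotopy balls, but their identification of $s$ with an instanton invariant turned out to be incorrect [G]. The known cases come from stabilizing by complex projective planes.

- Manolescu, Marengon, Sarkar and Willis [MMSW] proved an adjunction inequality in $\#^k\overline{\mathbb{CP}}{}^2$ and deduced the bound for Gluck twists.
- Ren [Re] extended that inequality by proving Pardon's conjecture on torus links. Ren and Willis [RW] developed these results for skein lasagna modules.
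- Manolescu and Piccirillo [MP] proposed looking for a slice knot that shares its zero surgery with a knot with $s\neq0$. Nakamura [N] excluded their family of examples, but not the general strategy. A large search appears in [DG].

Manolescu's 2026 survey [M] lists the question as open. It names homotopy spheres without 1-handles, and zero surgery homeomorphisms, as sources of candidates.

**New results.** Let $\mathcal Y_{\mathbb F}$ be the class of 4-manifolds $\partial N$, where $N$ is a compact connected 5-manifold built from handles of index at most 2 and $H_2(N;\mathbb F)=0$. This class is closed under connected sum and orientation reversal.

**Theorem 1.** *Let $Z$ be the complement of two open balls in some $Y\in\mathcal Y_{\mathbb F}$. Let $\Sigma\subset Z$ be an oriented cobordism without closed components from $L_0\subset S^3$ to $L_1\subset S^3$. There is a linear map $G:\mathrm{Lee}(L_0)\to\mathrm{Lee}(L_1)$ that preserves homological degree, is filtered of degree $\chi(\Sigma)$, and satisfies*
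$$G(\mathfrak s_{o_0})=\sum_o\lambda_o\,\mathfrak s_{o|L_1},\qquad \lambda_o\in\mathbb F^\times .$$
*The sum is over the orientations $o$ of $\Sigma$ that induce $o_0$.*

Some hypothesis on $H_2$ is necessary, because every knot is slice in $S^2\times S^2=\partial(S^2\times B^3)$.

**Corollary 2.** *Suppose $Y\in \mathcal Y_{\mathbb F}$, or $Y$ is a homotopy 4-sphere with a handle decomposition without 1-handles or without 3-handles.*

1. *If a knot $K$ bounds a surface of genus $g$ in $Y\setminus\mathring B^4$, then $|s_{\mathbb F}(K)|\le 2g$.*
2. *Links concordant in the twice-punctured $Y$ have isomorphic filtered Lee homology. In particular, a link bounding disjoint disks in $Y\setminus\mathring B^4$ has the invariant $d_L$ of the unlink.*

*Proof.* Suppose $Y\in\mathcal Y_{\mathbb F}$. For a component-preserving cobordism, $G$ is bijective. Apply this to the cobordism and to its reverse. A surface in $Y\setminus\mathring B^4$ gives a cobordism to an unlink after removing a small ball that meets each component in one disk.

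Now let $Y$ be a homotopy sphere as stated. Turning the decomposition over if necessary, $W=Y\setminus\mathring B^4$ has only handles of index at most 2. Thus $Y\#(-Y)=\partial(W\times I)\in\mathcal Y_{\mathbb F}$. Form this connected sum away from the surface. ∎

**Corollary 3.**

1. *Let $L$ be an R-link, meaning an $n$-component link whose zero surgery is $\#^nS^1\times S^2$. Then $d_L$ equals that of the unlink, and each component has $s_{\mathbb F}=0$.*
2. *If $K$ is ribbon and $S^3_0(K)\cong S^3_0(K')$, then $s_{\mathbb F}(K')=0$.*

*Proof.* For (1), attach 2-handles to $B^4$ along $L$, then $n$ 3-handles and a 4-handle. The result is a homotopy sphere without 1-handles, in which the cores are slice disks.

For (2), the exterior of a ribbon disk is a homology circle with handles of index at most 2. Attach a 2-handle along the zero-framed meridian of $K'$. This gives a homology ball $W$ with boundary $S^3$ and handles of index at most 2. The cocore is a slice disk for $K'$. Use $\partial(W\times I)$ as above. ∎

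It is also open whether $s$ vanishes on rationally slice knots [Lev, Q]. By work of Kawauchi and Levine [Lev], every strongly negative amphichiral knot is slice in one manifold $Z_0$, the boundary of a $B^3$-bundle over $\mathbb{RP}^2$. This manifold lies in $\mathcal Y_{\mathbb F}$ when $\operatorname{char}\mathbb F\ne2$. Corollary 2 therefore gives the following.

**Corollary 4.** *If $\operatorname{char}\mathbb F\ne2$, then $s_{\mathbb F}$ vanishes on every knot that is slice in some $\#^nZ_0$. This includes all knots obtained from strongly negative amphichiral knots by repeated connected sums and satellite operations $P$ with $P(\text{unknot})$ slice.*

We do not settle the question for arbitrary homotopy spheres, since it is unknown whether they all have decompositions without 1-handles. We also do not replace "ribbon" by "slice" in Corollary 3.

**Method and credits.** We cut $\Sigma$ along the 1-handles of $N$ and delete its intersections with the 2-handles. What remains is a self-cobordism of a tangle in $\mathbb R^3$ minus some balls. It induces a twisted endomorphism of a complex over a product of arc algebras, and $G$ is a weighted trace of this endomorphism.

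The trace respects the filtration if the complex is perfect, but in general it is not perfect. We construct cohomology operators that detect perfection (Proposition 4.2) and satisfy one relation for each 1-handle (Proposition 4.1). When $H_2(N;\mathbb F)=0$, these relations let us pass to a perfect complex while multiplying the trace by a nonzero scalar.

The connection between 1-handles and Hochschild homology comes from [Ro, MWW]. Our operators use the Batson–Seed deformation [BS] on an auxiliary circle. They were suggested by Rozansky's conjectural description of the Hochschild cohomology of arc algebras [Ro], by [GH], and by the belts of [SZ]. Koszul complexes of cohomology operators are standard in support theory [BIK].

## 2. Diagrams with holes

### 2.1. Bar-Natan homology

Let
$$R=\mathbb F[h],\qquad V=R[X]/(X^2-hX),\qquad \epsilon(1)=0,\quad\epsilon(X)=1 .$$
We use the dotted cobordism category of this Frobenius algebra [BN]. The *internal degree* is minus the usual quantum degree. Thus $h$ and $X$ have degree 2, and a link cobordism has degree $-\chi$. All modules are internally graded and all maps are homogeneous. We usually suppress internal shifts. A subscript $h$ means that $h$ is inverted. Unmarked tensor products are over $R$.

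Write $X_p$ for a dot at $p$. By neck cutting, a saddle between arcs through $p$ and $p'$, followed by its reverse, equals
$$X_p+X_{p'}-h. \tag{2.1}$$
Hence $X_p$ is homotopic to $h-X_{p'}$ when $p$ and $p'$ lie on one strand, on opposite sides of a crossing.

Let $C(L)$ be the complex of a link diagram and $H(L)$ its homology. Shade the diagram in checkerboard fashion, with the unbounded region white. We use Lee's theorem in the following form [Lee, T, BM]. The $R_h$-module $H(L)_h$ is free on homogeneous classes $\mathfrak s_o$, one for each orientation. The dot $X_p$ acts on $\mathfrak s_o$ by $h$ or $0$, according as the region to the left of $p$ is black or white. In particular, the lines $R_h\mathfrak s_o$ are the joint eigenspaces of the dots.

Setting $h=1$ in $H(L)_h$ gives $\mathrm{Lee}(L)$. Filtration level $\ge q$ is spanned by the images of the classes in $H(L)$ of internal degree $\le -q$.

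### 2.2. Arc algebras

A *hole* is a round disk with $2k$ marked boundary points, numbered counterclockwise. Its *base arc* runs from point $2k$ to point $1$.

The arc algebra $A_k$ [Kh] is the category of crossingless matchings in this disk, with dotted cobordisms as morphisms. We also regard it as an algebra, free of finite rank over $R$. Left modules are covariant functors.

The dots $x_1,\dots,x_{2k}$ at the marked points are central. Over $R[x_1,\dots,x_{2k}]$, the module $\operatorname{Hom}(a,a')$ is generated by a union of disks $1_{aa'}$, which spans its lowest degree part. The algebra is nonnegatively graded, and its degree zero part is spanned by the identity morphisms.

A *coloring* $c\in\{0,h\}^{2k}$ is *compatible* with $a$ if it is constant on each arc of $a$. It is *admissible* if it is compatible with some matching. Let $e_c\in(A_k)_h$ be the central idempotent projecting to the eigenspace $x_i=c_i$. The Frobenius algebra $V_h$ is a product of two algebras of rank one. So $e_c\operatorname{Hom}(a,a')_h$ has rank one if $c$ is compatible with both matchings, and is zero otherwise. Products of generators of these rank one modules are again generators.

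A *diagram with holes* $D$ is a tangle diagram in the complement of a finite set $J$ of holes in the plane, ending at the marked points. Hole $b$ has $2k_b$ points. To fix grading shifts, we orient $D$ with $k_b$ strands entering each hole $b$.

Filling the holes with matchings $\mathbf a=(a_b)$ gives a link diagram $D(\mathbf a)$. The complexes $C(D(\mathbf a))$ form a complex $C(D)$ of modules over
$$A_J=\bigotimes_{b\in J}A_{k_b}.$$
Let $\mathcal D(A_J)$ be the derived category of complexes whose total cohomology is finitely generated. An object is *perfect* if it is isomorphic to a bounded complex of finite sums of modules $\operatorname{Hom}(\mathbf a,-)$. These sums are all the finitely generated graded projectives, so the perfect objects form a thick subcategory.

An annular diagram $W$ with $2k'$ inner and $2k$ outer endpoints gives a complex $[W]$ of $(A_{k'},A_k)$-bimodules, namely $(a',a)\mapsto\operatorname{Hom}(a,W(a'))$. Inserting $W$ in a hole corresponds to the functor
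$$W^*E=[W]\otimes_{A_k}E .$$
If $W$ is flat, meaning crossingless, then $[W]$ is projective on each side. In that case $W^*$ is exact and preserves perfect objects.

### 2.3. Passing a strand across a hole

**Lemma 2.1.** *Let $\Phi,\Phi':A_k\to A_k$ be degree-preserving $R$-linear functors that fix all objects. Suppose both fix every $x_i$, or both send every $x_i$ to $h-x_i$. Then they are automorphisms, and they are naturally isomorphic.*

*Proof.* By degree, $\Phi(1_{aa'})$ is a scalar multiple of $1_{aa'}$. The composite of $1_{aa'}$ and $1_{a'a}$ is nonzero, as one sees using a constant coloring. Since $\Phi$ is bijective on $\operatorname{End}(a)$, the scalar is nonzero. So $\Phi$ is an automorphism, as is $\Phi'$.

The functor $\Phi^{-1}\Phi'$ fixes the dots, so it multiplies $\operatorname{Hom}(a,a')$ by a scalar $\lambda_{aa'}$. Composites of the generators are nonzero, so $\lambda_{aa'}\lambda_{a'a''}=\lambda_{aa''}$. For a fixed $a_0$, the scalars $\lambda_{a_0a}$ give a natural isomorphism with the identity. ∎

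Take the annular diagram with $2k$ radial legs, and add a strand with both ends on the outer base arc. In $W^0$ this strand is a small arc. In $W^+$ it goes around the hole over all the legs, and in $W^-$ it goes under them. A *pass* replaces $W^0$ by $W^\pm$, or conversely.

**Lemma 2.2.** *There is an automorphism $\kappa$ of $A_k$ fixing the objects, with $\kappa(x_i)=h-x_i$ and $\kappa^2\cong\mathrm{id}$, such that*
$$[W^+]\cong\kappa^*[W^0]\cong[W^-]$$
*in the derived category of bimodules. Here $\kappa^*$ twists the left action. The isomorphisms preserve both gradings.*

*Proof.* For each $a$, a sequence of $k$ Reidemeister II moves identifies the complex of $W^\pm(a)$ with $W^0(a)$ up to homotopy. There is no shift, because $W^\pm$ has $k$ crossings of each sign. So $[W^\pm]$ has cohomology only in degree zero. Its left action is given by a functor $A_k\to A_{k+1}$ with $a\mapsto W^0(a)$.

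By (2.1), this functor sends $x_i$ to $h-x_i$. By degree, it sends $1_{aa'}$ to a multiple of $W^0(1_{aa'})$. It therefore has the form $W^0\circ\kappa_\pm$. Lemma 2.1 gives $\kappa_+\cong\kappa_-$ and $\kappa_+^2\cong\mathrm{id}$. ∎

### 2.4. Cohomology operators

Let $HH^*(A_k)$ be Hochschild cohomology over $R$. A class $u\in HH^{2j}(A_{k_b})$ gives natural morphisms $u^b:E\to E[2j]$ for $E\in\mathcal D(A_J)$. Thus the commutative ring
$$\mathcal H=\bigotimes_b HH^{\mathrm{even}}(A_{k_b})$$
maps to the center of $\operatorname{Ext}^*(E,E)$. Let $\mathcal N(E)\subset\mathcal H$ be the ideal of elements that act nilpotently.

We use the following standard fact.

**(N)** Suppose a chain map $E\to E[2j]$ preserves a finite filtration and is nilpotent, in the derived category, on each graded piece. Then it is nilpotent in the derived category.

Indeed, if an endomorphism of a triangle vanishes on the outer terms, its square vanishes on the middle term. In particular, a homogeneous element of $\mathcal H$ that is nilpotent on each graded piece lies in $\mathcal N(E)$.

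## 3. Construction of the operators

### 3.1. An invariant of pure mixed complexes

A *mixed complex* is a sequence of modules $\mathcal C^p$, $-k\le p\le k$, with maps $d$ and $\delta$ that raise and lower the *index* $p$ by one, such that
$$d^2=\delta^2=d\delta+\delta d=0.$$
Changing the signs of both maps gives an isomorphic mixed complex. Call $\mathcal C$ *pure* if $M=H(\mathcal C,d)$ and $M'=H(\mathcal C,\delta)$ are both concentrated in index zero.

Let $z$ have homological degree 2 and internal degree $-2$. Set
$$O=(\mathcal C[z],\,d+z\delta),\qquad U=(\mathcal C[z],\,\delta+zd),$$
where $\mathcal C^p$ has homological degree $p$ in $O$ and $-p$ in $U$. Multiplication by $z^{k+p}$ on $\mathcal C^p$ defines a chain map $\psi:O\to U[2k]$. It becomes an isomorphism when $z$ is inverted.

Suppose $\mathcal C$ is pure. The long exact sequences for multiplication by $z$ give $H(O)=M[z]$ and $H(U)=M'[z]$. There is no cohomology in negative degrees, so the derived category contains unique morphisms $i:M\to O$ and $i':M'\to U$ inducing the identity on $H^0$. The morphisms $z^ni'$ identify $U$ with $\bigoplus_{n\ge0}M'[-2n]$. Hence there are unique classes $\Psi_j\in\operatorname{Ext}^{2j}(M,M')$ with
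$$\psi\, i=\sum_{j=0}^k z^{k-j}\,i'\,\Psi_j . \tag{3.1}$$
On cohomology $\psi$ induces $z^k\Psi_0$, so $\Psi_0$ is an isomorphism. Define
$$F_{\mathcal C}=\sum_j\Psi_0^{-1}\Psi_j\,z^{-j}\ \in\ 1+\bigoplus_{j\ge1}\operatorname{Ext}^{2j}(M,M)\,z^{-j}.$$
Enlarging $k$ does not change $F_{\mathcal C}$. If $\mathcal C$ is a module placed in index zero, then $F_{\mathcal C}=1$. We need two formal properties.

**Naturality.** A map of pure mixed complexes induces a map on $d$-cohomology that intertwines their classes $F$. This holds because it commutes with $\psi$, $i$ and $i'$.

**Multiplicativity.** Consider a tensor product of pure mixed complexes of modules or bimodules, over $R$ or over arc algebras. Suppose one factor has terms and cohomology that are projective over the ring in question. Then the product is pure, and $F_{\mathcal C\otimes\tilde{\mathcal C}}=F_{\mathcal C}\otimes F_{\tilde{\mathcal C}}$.

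To see this, note that $O$, $U$ and $\psi$ are multiplicative. Write (3.1) for each factor as a chain homotopy, using projective resolutions of $M$ and $M'$. Then tensor the two identities. Projectivity ensures that the tensor products of the resolutions are again resolutions.

### 3.2. Auxiliary circles

Let $T$ be a checkerboard-shaded flat diagram, with holes or in an annulus. Let $\gamma$ be a union of disjoint oriented circles transverse to $T$, and place $\gamma$ over $T$. Say there are $2n$ crossings.

Write the cube of resolutions using exterior variables $\theta_i$, and give a state $\nu\in\{0,1\}^{2n}$ the index $|\nu|-n$. Let $S_i$ be the saddle at crossing $i$, in either direction. Put $\eta_i=1$ if $\gamma$ passes there from white to black, and $\eta_i=-1$ otherwise. Define
$$d=\sum_i\theta_iS_i,\qquad \delta=\sum_i\eta_i\frac{\partial}{\partial\theta_i}S_i .$$
Then $d\delta+\delta d=\sum\eta_iS_i^2$. By (2.1), $S_i^2$ is the sum of the dots on the two adjacent segments of $\gamma$, minus $h$. The signs $\eta_i$ alternate along $\gamma$, so the sum vanishes.

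We obtain a mixed complex $\mathcal C(T,\gamma)$. With $d$ it is the usual complex with $\gamma$ over $T$. With $\delta$ it is isomorphic to the usual complex with $\gamma$ under $T$. Dots on $\gamma$, and oriented saddles of $\gamma$ away from $T$, give maps of mixed complexes.

**Lemma 3.1.** *Removing a bigon between $\gamma$ and $T$ gives a map of mixed complexes that is an isomorphism on $d$-cohomology. It commutes with dots outside the region of the move.*

*Proof.* Call the two crossings $1$ and $2$, and write their variables last in each monomial. The states $1$ and $\theta_1\theta_2$ both give a local flat tangle $e$. One middle state, say $\theta_1$, gives the tangle $t$ with the bigon removed. The other gives $e$ together with a circle.

The standard Reidemeister II equivalence $\mu$ [BN] is the identity on $\theta_1$ and zero on the two extreme states. On $\theta_2$ it caps off the circle and applies minus the saddle $e\to t$.

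Since $\eta_2=-\eta_1$, the local differentials are
$$d(1)=\theta_1S_1+\theta_2S_2,\qquad \delta(\theta_1\theta_2)=\eta_1(\theta_1S_2+\theta_2S_1).$$
In each expression the first term is the saddle $e\to t$, and the second splits off the circle. So $\mu$ kills both expressions. It commutes with the terms from all other crossings. ∎

Now let $T$ consist of $2k$ radial legs in an annulus, with the base region white. Let $\gamma$ be the counterclockwise core circle. Write $\mathcal C_k$ for the resulting mixed complex of $A_k$-bimodules. Let $V$ act through a dot on $\gamma$ in the base region.

Closing up the extra strand in Lemma 2.2 shows that $\mathcal C_k$ is pure, with
$$M\cong\kappa^*A_k\otimes V$$
as a bimodule with $V$-action. The Ext algebra of this object is $HH^*(A_k)\otimes V$. We therefore obtain
$$F_{\mathcal C_k}=1+\sum_{j=1}^k(u_j+v_jX)\,z^{-j},\qquad u_j,v_j\in HH^{2j}(A_k). \tag{3.2}$$
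For a hole $b$, write $F^b\in\mathcal H\otimes V[z^{-1}]$ for this series, and $u_j^b,v_j^b$ for its coefficients.

## 4. Two properties of the operators

**Proposition 4.1 (product relation).** *Let $T$ be a flat diagram with holes, all of whose base arcs border white regions. Let $\Gamma$ be a connected component of the union of $T$ and the holes. Then every coefficient of*
$$\prod_{b\in\Gamma}F^b-1,$$
*with respect to the basis $z^{-j},\,Xz^{-j}$, acts as zero on $C(T)$.*

*Proof.* The other components contribute a tensor factor to $C(T)$. So assume $T=\Gamma$, with the inherited shading, and view it in $S^2$. Say it has $m\ge1$ holes.

Draw a counterclockwise circle $\gamma_b$ around each hole, with a point $p_b$ in its base region. By multiplicativity, $\mathcal C(T,\bigsqcup\gamma_b)$ is pure. Its $d$-cohomology is $\kappa^*C(T)\otimes V^{\otimes m}$, twisted at every hole. Its class $F$ is $\bigotimes_bF^b$, where $F^b$ uses the $b$-th copy of $V$.

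Choose a spanning tree of $\Gamma$. Along each tree edge, join the two auxiliary circles by a band parallel to that edge. These $m-1$ saddles produce one circle $\gamma$. Each tree edge now forms a bigon with $\gamma$; remove these bigons. The other edges form a crossingless matching in the disk outside $\gamma$, so their crossings can also be removed by successive bigons. We obtain a map of mixed complexes
$$\mu:\mathcal C\big(T,\textstyle\bigsqcup\gamma_b\big)\longrightarrow C(T)\otimes V,$$
whose target lies in index zero. Let $\bar\mu$ be the induced map on $d$-cohomology.

*The map $\bar\mu$ is surjective.* It suffices to check each saddle after filling the holes. The source is then a diagram of an unlink, with free homology of some rank $2\rho$. The target is a diagram of an unlink with one fewer component, of rank $\rho$. The cone is the complex of the diagram with a half-twisted band, which is also an unlink of rank $\rho$.

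The kernel of the saddle map has rank at least $\rho$. By the long exact sequence, its cokernel is then a rank zero submodule of the free homology of the cone. So the cokernel vanishes.

*The map $\bar\mu$ kills the image of $X_{p_b}-X_{p_{b'}}$.* Both points lie in white regions, so they are separated along $\gamma$ by an even number of crossings. By (2.1), the two dots are homotopic after the saddles.

It follows that $\bar\mu=g\circ(1\otimes\mathrm{mult})$, where $\mathrm{mult}:V^{\otimes m}\to V$ is multiplication and
$$g:\kappa^*C(T)\otimes V\to C(T)\otimes V$$
is surjective. Both sides are $R$-free of the same finite rank, so $g$ is an isomorphism.

Naturality gives $\bar\mu\circ\bigotimes_bF^b=\bar\mu$. Cancel $g$ and precompose with the unit of $V^{\otimes m}$. This gives $\prod_bF^b=1$ on $C(T)$. ∎

**Proposition 4.2 (perfection criterion).** *Let $E\in\mathcal D(A_J)$. If all the classes $u_j^b$ and $v_j^b$ lie in $\mathcal N(E)$, then $E$ is perfect.*

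*Proof.* Induct on $\sum k_b$. If this sum is zero, then $A_J=R$ and every object is perfect. Otherwise fix a hole with $k=k_b>0$. For $1\le l<2k$, let $\cup_l$ be the flat annular diagram with $2k-2$ through strands and an arc joining outer points $l$ and $l+1$.

**Step 1: each $\cup_l^*E$ is perfect.** Lemma 3.1 gives a $V$-linear map of pure mixed complexes
$$[\cup_l]\otimes_{A_k}\mathcal C_k\longrightarrow\mathcal C_{k-1}\otimes_{A_{k-1}}[\cup_l],$$
which induces a degree-preserving isomorphism $g$ on $d$-cohomology.

For each inner matching $a$, both cohomologies are the right module $\operatorname{Hom}(-,\cup_l(a))\otimes V$. Write $g=g_0\otimes1+g_1\otimes X$. By Yoneda's lemma, $g_1$ is given by elements of $\operatorname{End}(\cup_l(a))$ of degree $-2$. So $g_1=0$.

Naturality now shows that $g_0$ intertwines the individual coefficients of (3.2) for $k$ and for $k-1$. After tensoring with $E$, we find that $\cup_l^*E$ satisfies the hypothesis of the proposition. It is perfect by induction.

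**Step 2: a factorization of $v_k$.** Reduce (3.1) modulo $z$. This shows that the top class $\Psi_k$ of $\mathcal C_k$ is represented by the projection from $(\mathcal C_k,d)$ to the all-zero state, followed by the inclusion of that state in $(\mathcal C_k,\delta)$.

Let $W_\nu$ be the flat annular diagram of the state $\nu$, and number the crossings by their legs. Let $\mathcal C'$ and $\mathcal C''$ consist of the states with $\nu_1=0$ and $\nu_1=1$ respectively. Then $\mathcal C'$ is a quotient complex for $d$ and a subcomplex for $\delta$. Consequently $\kappa^*v_k$ is the composite
$$\kappa^*A_k\xrightarrow{\ \alpha\ }(\mathcal C',d)\longrightarrow [W_{0\cdots0}][k]\longrightarrow(\mathcal C',\delta)[2k]\xrightarrow{\ \beta\ }\kappa^*A_k[2k]. \tag{4.1}$$
Here $\alpha$ is the unit $\kappa^*A_k\to\kappa^*A_k\otimes V=M$, followed by projection. The map $\beta$ is inclusion, followed by $\Psi_0^{-1}$ and $1\otimes\epsilon$.

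We claim that $\alpha$ and $\beta$ are isomorphisms. Fill the annulus with matchings on both sides. Then $\mathcal C_k$, with either differential, computes an unlink, of rank $2\rho$ say. Smoothing crossing 1 merges the split unknot $\gamma$ into another component. So $\mathcal C'$ and $\mathcal C''$ compute unlinks of rank $\rho$.

The connecting maps therefore have rank zero. They vanish because their targets are free. We get exact sequences of free $R$-modules
$$0\to H(\mathcal C'',d)\to M\to H(\mathcal C',d)\to0,$$
$$0\to H(\mathcal C',\delta)\to M'\to H(\mathcal C'',\delta)\to0 .$$

The 0-smoothing joins the outer half of a leg to the following segment of $\gamma$, and the inner half to the preceding segment. So on $\mathcal C'$, the element $X\in V$ acts as the left action $\xi$ of $x_1$. Note that $\xi^2=h\xi$.

The surjection $M\to H(\mathcal C',d)$ thus factors through $M/(X-\xi)M=\kappa^*A_k$. Comparing ranks shows that $\alpha$ is an isomorphism.

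Identify $M'$ with $M$ by $\Psi_0$. Then $H(\mathcal C',\delta)$ lies in
$$\ker(X-\xi)=(X+\xi-h)\,(\kappa^*A_k\otimes 1).$$
It has the same rank as this kernel and is an $R$-direct summand of $M$, so it equals the kernel. The map $1\otimes\epsilon$ carries the kernel isomorphically onto $\kappa^*A_k$. So $\beta$ is an isomorphism.

**Step 3: conclusion.** A nonzero state with $\nu_1=0$ has $(\nu_l,\nu_{l+1})=(0,1)$ for some $l<2k$. Then $W_\nu$ joins outer points $l$ and $l+1$. Hence $W_\nu^*E=W'^*\cup_l^*E$ for some flat $W'$, and this object is perfect by Step 1.

After tensoring with $E$, the two middle arrows of (4.1) therefore have perfect cones. So $\kappa^*v_k$ acts invertibly on $\kappa^*E$ in the Verdier quotient by the perfect objects. It also acts nilpotently, so $\kappa^*E$ is zero in that quotient. Thus $\kappa^*E$ is perfect, and so is $E$. ∎

## 5. An integrality theorem for traces

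Let $\sigma$ be a permutation of $J$ such that $k_b$ has a constant value $k_r$ on each orbit $r$. It acts on $A_J$ by permuting the factors. A *twisted endomorphism* of $E\in\mathcal D(A_J)$ is a morphism $\phi:E\to\sigma^*E$ of homological degree zero and any internal degree.

For each admissible coloring $c$ of $2k$ points, fix a compatible matching $a_c$, and put
$$w(c)=(-1)^{\#\{i\,:\,c_i=0\}/2}\,h^{-k}.$$
For $f\in V$ we have $\epsilon(f)=(f(h)-f(0))/h$. So for any matching $a$ and any $f\in\operatorname{End}(a)=V^{\otimes k}$,
$$\sum_{c\text{ compatible with }a}w(c)f(c)=\epsilon^{\otimes k}(f)\in R. \tag{5.1}$$

Let $\mathbf c=(c_r)$ assign an admissible coloring to each orbit. Using $c_r$ at every hole of $r$ gives a $\sigma$-invariant idempotent $e_{\mathbf c}$ and a $\sigma$-invariant filling $\mathbf a_{\mathbf c}$. Put $w(\mathbf c)=\prod_r w(c_r)$, with one factor for each orbit. Define
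$$\operatorname{Tr}(\phi)=\sum_{\mathbf c}w(\mathbf c)\,\operatorname{str}\Big(\phi_*\ \Big|\ e_{\mathbf c}H\big(E(\mathbf a_{\mathbf c})\big)_h\Big)\in R_h .$$
Here $\operatorname{str}$ is the alternating trace. It is defined, and is additive in long exact sequences, because every graded $R_h$-module is free.

**Lemma 5.1.** *If $E$ is perfect, then $\operatorname{Tr}(\phi)\in R$.*

*Proof.* Represent $\phi$ by a chain map on a bounded complex of projectives. By the Hopf trace formula, it suffices to treat $E=\operatorname{Hom}(\mathbf a,-)$. Then $\phi$ is determined by the image of the identity, which by linearity we may take to be a pure tensor.

The trace is now a product over orbits, so consider one orbit, of size $m$. With a suitable numbering,
$$\phi(y_1\otimes\dots\otimes y_m)=y_2f_1\otimes y_3f_2\otimes\dots\otimes y_1f_m,\qquad f_i:a_i\to a_{i+1}.$$
Put $f=f_m\cdots f_1\in\operatorname{End}(a_1)$.

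Suppose $c$ is compatible with every $a_i$. Choose generators $y_i$ of $e_c\operatorname{Hom}(a_i,a_c)_h$ and write $y_{i+1}f_i=\lambda_iy_i$. The trace at $c$ is $\prod\lambda_i=f(c)$. For any other $c$, both the trace and $e_cf$ vanish. Now apply (5.1). ∎

**Lemma 5.2.** *Let $\phi$ be a twisted endomorphism of $E$. Let $r$ be an orbit of size $m$, and let $u\in HH^{2j}(A_{k_r})$ be homogeneous. There is an object $E'$ with a twisted endomorphism $\phi'$ such that:*

1. *$E'$ has a finite filtration whose graded pieces are quasi-isomorphic to finite sums of shifts of $E$;*
2. *$u^b-u^{b'}\in\mathcal N(E')$ for all $b,b'\in r$;*
3. *$\operatorname{Tr}(\phi')=m\operatorname{Tr}(\phi)$.*

*Proof.* Replace $E$ by a projective resolution, so that $\phi$ is a chain map. For each $k$ choose a projective bimodule resolution $P_k$ of $A_k$. Then $P=\bigotimes_bP_{k_b}$ resolves $A_J$, and $\sigma$ acts on it by permuting factors with Koszul signs.

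Represent $u$ by a chain map $P_{k_r}\to P_{k_r}[2j]$. Applying it in each factor gives operators $\tilde u^b$ on $P$, for $b\in r$. They commute strictly and are permuted by $\sigma$.

Let $\Pi\subset\mathbb F^r$ be the subspace of vectors with coordinate sum zero, placed in homological degree $2j-1$. Let $\iota_b$ be contraction with the $b$-th coordinate. Define
$$E'=\Lambda^*\Pi\otimes_{\mathbb F}P\otimes_{A_J}E,$$
adding $\sum_{b\in r}\iota_b\otimes\tilde u^b\otimes1$ to the tensor product differential. Then $\phi'=\sigma\otimes\sigma\otimes\phi$ is a twisted endomorphism.

The filtration by exterior degree proves (1). Additivity gives
$$\operatorname{Tr}(\phi')=\det(1-\sigma\mid\Pi)\operatorname{Tr}(\phi).$$
The characteristic polynomial of $\sigma$ on $\Pi$ is $(t^m-1)/(t-1)$, which proves (3).

For (2), exterior multiplication by the difference of the basis vectors at $b$ and $b'$ is a null-homotopy of $\tilde u^b-\tilde u^{b'}$ on $E'$. It remains to compare $\tilde u^b$ with the central operator $u^b$.

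Both are represented by filtered chain maps on $P\otimes_{A_J}E'$, and they agree in the derived category on the graded pieces. By (N), $(u^b-u^{b'})-(\tilde u^b-\tilde u^{b'})$ is nilpotent. Its second term is zero in the derived category, which proves (2). ∎

**Theorem 5.3.** *Let $D=D_1\sqcup\dots\sqcup D_n$, where the $D_i$ are diagrams with holes lying in disjoint disks, with hole sets $J_i$. Assume that:*

- *all base arcs border white regions;*
- *the size of every orbit of $\sigma$ is nonzero in $\mathbb F$;*
- *the matrix $m_{ir}=|J_i\cap r|$ has linearly independent columns over $\mathbb F$.*

*Then $\operatorname{Tr}(\phi)\in R$ for every twisted endomorphism $\phi$ of $C(D)$.*

*Proof.* The complex $C(D)$ has a finite filtration whose pieces are the modules of its flat resolutions. Resolving crossings preserves the shading. In each resolution, $J_i$ is a union of hole sets of connected components. By Proposition 4.1 and (N), the coefficients of $\prod_{b\in J_i}F^b-1$ lie in $\mathcal N(C(D))$.

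Apply Lemma 5.2 successively, for every orbit and every coefficient $u_j,v_j$ of (3.2). We obtain $(E,\phi')$ with $\operatorname{Tr}(\phi')=\lambda\operatorname{Tr}(\phi)$ and $\lambda\in\mathbb F^\times$. By (N), each step preserves the nilpotence statements already obtained.

Work in $(\mathcal H/\mathcal N(E))\otimes V[z^{-1}]$. There $F^b$ depends only on the orbit $r$ of $b$; call it $F^r$. We have
$$\prod_r(F^r)^{m_{ir}}=1\qquad(1\le i\le n).$$
Suppose some $F^r\ne1$. Let $j\ge1$ be least such that some $F^r$ has a nonzero coefficient $F^r_j$ of $z^{-j}$. Then $\sum_r m_{ir}F^r_j=0$ for all $i$. This contradicts the independence of the columns.

So all $u_j^b$ and $v_j^b$ lie in $\mathcal N(E)$. Proposition 4.2 shows that $E$ is perfect, and Lemma 5.1 finishes the proof. ∎

## 6. Proof of Theorem 1

Write $Y=\partial N$ as in the definition of $\mathcal Y_{\mathbb F}$. We may assume that $\Sigma$ is nonempty and that $N$ has one 0-handle.

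### Step 1. A positive presentation

The 2-handles are attached along loops in $Y_1=\#^nS^1\times S^3$. In dimension four, these loops are determined up to isotopy by the cyclic words they represent in the free group.

For each generator $x$, add a cancelling handle pair with generator $y$ and relator $xy$. By sliding over this 2-handle, replace each $x^{-1}$ in the original relators by $y$. Then add one more cancelling pair, with generator $t$ and relator $t$. Slides over it append copies of $t$ to the other relators.

We may thus assume that every relator is a positive word whose length is nonzero in $\mathbb F$. Let $n$ and $Y_1$ refer to this new decomposition.

Let $J$ be the set of all occurrences of letters in the relators, and let $J_i$ be the set of occurrences of the $i$-th generator. Let $\sigma$ send each letter to the next one in its cyclic word. The orbits of $\sigma$ are the relators. The matrix $m_{ir}=|J_i\cap r|$ is the cellular boundary map $C_2(N)\to C_1(N)$. Since $H_2(N;\mathbb F)=0$, its columns are independent over $\mathbb F$, and hence also over $\mathbb Z$.

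### Step 2. Cutting the surface

The manifold $Y$ is obtained from $Y_1$ by replacing one tube $S^1\times B^3$ for each relator $r$ by $D^2\times S^2$. Move the two deleted balls away from these pieces.

By transversality, we may assume that $\Sigma$ meets the piece for $r$ in $D^2\times P_r$, where $P_r$ is a finite subset of the equator. A finger move makes $P_r$ nonempty. Let $\Sigma^0$ be $\Sigma$ with these disks removed. Orientations of $\Sigma^0$ and of $\Sigma$ correspond bijectively.

Now $Y_1$ is the double of $Q=\natural^nS^1\times B^3$. By general position, the one-dimensional spine of the second half misses $\Sigma^0$, the tubes and the two balls. Join it to the balls by arcs that miss $\Sigma^0$ and the tubes. Remove the balls together with a thin neighborhood of the spine and the arcs. What remains is a copy of $Q$ containing $\Sigma^0$ and the tubes, with $L_0$ and $L_1$ lying in disjoint 3-balls in $\partial Q$.

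We use the following model of $Q$. Take a large ball $B\subset\mathbb R^3$ containing disjoint round balls $B_0,\dots,B_n$ centered on $\mathbb R^2$. In $[0,1]\times B$, glue $1\times B_i$ to $0\times B_i$ for $i=1,\dots,n$. Place $L_0$ in $0\times B_0$ and $L_1$ in $1\times B_0$.

For each $b\in J_i$, choose a small ball in $B_i$ centered on $\mathbb R^2$. Mark on its equator the points $P_r$, where $b\in r$. As time runs from 0 to 1, move these balls disjointly by rigid planar motions, so that the marked ball $b$ ends at the marked ball $\sigma b$.

The tracks close up to tubes spelling the relators. A full rotation of a ball changes the framing of its tube by the generator of $\pi_1SO(3)$, so both framings can be realized. After an ambient isotopy of $Q$, we may assume that the parametrized surgery tubes are these tracks.

Make $\Sigma^0$ transverse to $B_1,\dots,B_n$ and cut along them. The intersection is a tangle with a diagram $D=D_1\sqcup\dots\sqcup D_n$, where $D_i$ has hole set $J_i$.

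For any orientation of $\Sigma$, let $t_r$ be the signed count of $P_r$. The signed count of endpoints of $D_i$ is zero, so $\sum_r m_{ir}t_r=0$ for all $i$. Therefore
$$t_r=0\quad\text{for every }r\text{ and every orientation of }\Sigma. \tag{6.1}$$
In particular, $|P_r|=2k_r$ is even. Number $P_r$ counterclockwise, and use this numbering at every hole of $r$.

A pass reverses the shading around one hole and leaves it unchanged around the others. After an isotopy of the tangle inside the balls $B_i$, extended to $\Sigma^0$, all base arcs of $D$ border white regions. The hypotheses of Theorem 5.3 now hold.

### Step 3. The map of the cut surface

The cut surface is a cobordism from $D\sqcup L_0$ to $D\sqcup L_1$ during which the holes are permuted by $\sigma$. By general position, it is described by a sequence of:

- planar isotopies carrying the holes along;
- Reidemeister moves;
- births, deaths and saddles;
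- passes.

Passes occur when a strand crosses the vertical line above or below a ball. They are the usual additional moves for diagrams with coupons [RT].

For each diagram in the sequence, take its complex and twist it by $\kappa$ at each hole whose base arc borders a black region. The first three kinds of moves give the usual local maps, which are $A_J$-linear. A pass gives an isomorphism in $\mathcal D(A_J)$, by Lemma 2.2 and $\kappa^2\cong\mathrm{id}$.

At both ends all base arcs are white. The composite is therefore a morphism
$$\Phi:C(D)\otimes C(L_0)\longrightarrow\sigma^*C(D)\otimes C(L_1)$$
of homological degree zero and internal degree $-\chi(\Sigma^0)$. We do not need $\Phi$ to be independent of the choices made.

Fix a filling and invert $h$. We claim that each move sends a generator $\mathfrak s_o$ to a sum with unit coefficients, indexed by the extensions of $o$ over the elementary cobordism.

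Reidemeister moves and passes are isomorphisms commuting with the dots outside the region of the move, so they match the corresponding eigenlines. For births and deaths, the claim follows from the formulas for the unit and counit.

A saddle also commutes with the outside dots. It therefore kills $\mathfrak s_o$ unless $o$ extends, and otherwise sends it into the corresponding eigenline. In the latter case the two arcs have the same eigenvalue, so (2.1) acts by $\pm h$. The coefficient is then a unit. This proves the claim.

### Step 4. Taking the trace

For each $\mathbf c$ as in Section 5, put $H_{\mathbf c}=e_{\mathbf c}H(D(\mathbf a_{\mathbf c}))_h$. The morphism $\Phi$ induces
$$\Phi_{\mathbf c}:H_{\mathbf c}\otimes H(L_0)_h\to H_{\mathbf c}\otimes H(L_1)_h .$$
Using the partial alternating trace, define
$$\widetilde G=\sum_{\mathbf c}w(\mathbf c)\operatorname{str}_{H_{\mathbf c}}(\Phi_{\mathbf c}):H(L_0)_h\longrightarrow H(L_1)_h .$$

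*Degree.* The map $\widetilde G$ preserves homological degree. Its internal degree is
$$-\chi(\Sigma^0)-\sum_r2k_r=-\chi(\Sigma).$$

*Matrix entries.* All base arcs are white, so a coloring at a hole records which strands point in and which point out, by the same rule at every hole. It is admissible exactly when $k_b$ strands point in. Thus $H_{\mathbf c}$ has a basis indexed by the orientations of $D$ with boundary pattern $\mathbf c$.

By Step 3, the diagonal terms in the trace correspond to orientations of the cut surface that agree on the two copies of $D$. These are orientations of $\Sigma^0$. By (6.1), each orientation of $\Sigma^0$ occurs for exactly one $\mathbf c$.

So the coefficient of $\mathfrak s_{o_1}$ in $\widetilde G(\mathfrak s_{o_0})$ is a sum of units, one for each orientation of $\Sigma$ inducing $o_0$ and $o_1$. Since $\Sigma$ has no closed components, there is at most one such orientation. No cancellation can occur.

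*Integrality.* Let $\alpha\in C(L_0)$ be a homogeneous cycle of homological degree $p$. Let $\beta:C(L_1)\to R[-p]$ be a homogeneous chain map. Then $\phi=(1\otimes\beta)\,\Phi\,(1\otimes\alpha)$ is a twisted endomorphism of $C(D)$. Theorem 5.3 gives
$$\beta\big(\widetilde G[\alpha]\big)=\operatorname{Tr}(\phi)\in R .$$
By the universal coefficient theorem over the principal ideal domain $R$, such maps $\beta$ realize every homogeneous functional on the free module $H^p(L_1)/\text{torsion}$. Hence $\widetilde G$ carries the image of $H(L_0)$ into the image of $H(L_1)$.

Set $h=1$, and let $G$ be the resulting map. By the description of the filtration in Section 2.1, integrality and the degree computation show that $G$ is filtered of degree $\chi(\Sigma)$. Its matrix entries have the required form. This proves Theorem 1. ∎

## References

[BN] D. Bar-Natan, *Khovanov's homology for tangles and cobordisms*, Geom. Topol. 9 (2005).

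[BM] D. Bar-Natan, S. Morrison, *The Karoubi envelope and Lee's degeneration of Khovanov homology*, Algebr. Geom. Topol. 6 (2006).

[BS] J. Batson, C. Seed, *A link-splitting spectral sequence in Khovanov homology*, Duke Math. J. 164 (2015).

[BIK] D. Benson, S. Iyengar, H. Krause, *Local cohomology and support for triangulated categories*, Ann. Sci. Éc. Norm. Supér. 41 (2008).

[DG] N. Dunfield, S. Gong, *Ribbon concordances and slice obstructions: experiments and examples*, arXiv:2512.21825.

[FGMW] M. Freedman, R. Gompf, S. Morrison, K. Walker, *Man and machine thinking about the smooth 4-dimensional Poincaré conjecture*, Quantum Topol. 1 (2010).

[G] S. Gong, *On the Kronheimer–Mrowka concordance invariant*, J. Topol. 14 (2021).

[GH] E. Gorsky, M. Hogancamp, *Hilbert schemes and y-ification of Khovanov–Rozansky homology*, Geom. Topol. 26 (2022).

[Kh] M. Khovanov, *A functor-valued invariant of tangles*, Algebr. Geom. Topol. 2 (2002).

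[KM] P. Kronheimer, T. Mrowka, *Gauge theory and Rasmussen's invariant*, J. Topol. 6 (2013).

[Lee] E. S. Lee, *An endomorphism of the Khovanov invariant*, Adv. Math. 197 (2005).

[Lev] A. S. Levine, *A note on rationally slice knots*, arXiv:2212.12951.

[M] C. Manolescu, *From knots to four-manifolds*, arXiv:2601.05425.

[MMSW] C. Manolescu, M. Marengon, S. Sarkar, M. Willis, *A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds*, Duke Math. J. 172 (2023).

[MP] C. Manolescu, L. Piccirillo, *From zero surgeries to candidates for exotic definite 4-manifolds*, J. Lond. Math. Soc. 108 (2023).

[MWW] C. Manolescu, K. Walker, P. Wedrich, *Skein lasagna modules and handle decompositions*, Adv. Math. 425 (2023).

[N] K. Nakamura, *Trace embeddings from zero surgery homeomorphisms*, arXiv:2203.14270.

[P] J. Pardon, *The link concordance invariant from Lee homology*, Algebr. Geom. Topol. 12 (2012).

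[Q] *Rationally slice knots that are not biprojectively H-slice*, arXiv:2610.41996.

[Ra] J. Rasmussen, *Khovanov homology and the slice genus*, Invent. Math. 182 (2010).

[Re] Q. Ren, *Lee filtration structure of torus links*, arXiv:2305.16089.

[RW] Q. Ren, M. Willis, *Khovanov homology and exotic 4-manifolds*, arXiv:2402.10452.

[RT] N. Reshetikhin, V. Turaev, *Ribbon graphs and their invariants derived from quantum groups*, Comm. Math. Phys. 127 (1990).

[Ro] L. Rozansky, *A categorification of the stable SU(2) Witten–Reshetikhin–Turaev invariant of links in $S^2\times S^1$*, arXiv:1011.1958.

[SZ] I. Sullivan, M. Zhang, *Kirby belts, categorified projectors, and the skein lasagna module of $S^2\times S^2$*, preprint (2024).

[T] P. Turner, *Calculating Bar-Natan's characteristic two Khovanov homology*, J. Knot Theory Ramifications 15 (2006).
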